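\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hk}{\mathsf{h}}
\newcommand{\vir}{\mathrm{vir}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{Large $N$ duality for circle bundles over Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large $N$ duality for circle bundles over surfaces of genus at least
two. The $1/N$ expansion of their $SU(N)$ Chern--Simons invariants is given to all
orders by the Gromov--Witten invariants of a symplectic Calabi--Yau threefold, the
twistor space of an Einstein four-manifold which they bound. We compute these
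invariants in closed form. The non-chiral Gross--Taylor series of two-dimensional
Yang--Mills theory is obtained as a limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$, and let $p\geq 0$ be an
integer such that
$$
n=2g-2+p>0.
$$
Let $M$ be the total space of a complex line bundle of degree $-p$ over $\Sigma$,
and let $Y$ be the circle bundle at infinity. When $g\geq 2$, every principal circle
bundle over $\Sigma$ arises in this way, up to orientation. The manifold $M$ carries
a complete anti-self-dual Einstein metric of negative scalar curvature, which we
write down in Section \ref{metric}. For $p=0$ it is the hyperbolic manifold
$H^4/\pi_1(\Sigma)$. Let
$$
\pi:X\to M
$$
be its twistor space, the sphere bundle of orthogonal complex structures on $TM$
compatible with the orientation. By the work of Reznikov and Fine--Panov
\cite{Rez, Fin-Pan}, $X$ has a natural symplectic form $\omega$ with $c_1(X)=0$.
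We scale $\omega$ so that the fibers have area one. It is compatible with the almost
complex structure $J$ of Eells and Salamon \cite{Eel-Sal}, whose holomorphic curves
are the fibers and the lifts of minimal surfaces in $M$.

Let $\Mbar_h(X,\beta)$ be the moduli space of connected $J$-holomorphic stable maps
of genus $h$ and class $\beta$ whose image is not contained in a fiber. We will see
that it is compact. Its virtual dimension is zero. Write
$\pi_*\beta=d(\beta)[\Sigma]$, and define
\begin{eqnarray*}
F_h(Q,y) & = & \sum_{\beta} Q^{\omega(\beta)}y^{d(\beta)}
\deg\,[\Mbar_h(X,\beta)]^{\vir},\\
F(\lambda;Q,y) & = & \sum_{h\geq 0}\lambda^{2h-2}F_h(Q,y),\\
e^{F(\lambda;Q,y)} & = & \sum_{j,d}\lambda^{2j}y^d Z_{j,d}(Q).
\end{eqnarray*}
These are formal power series in $Q^{1/2}$.

Let $\tau_{N,k}$ denote the Chern--Simons invariant of Witten and
Reshetikhin--Turaev \cite{Wit, Res-Tur} for $SU(N)$ at level $k$, and put $K=N+k$.
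For a suitable orientation and framing of $Y$ one has \cite{Han, Bla-Tho}
\begin{equation}\label{eqn:WRT}
\tau_{N,k}(S^3)=S_{00},\qquad
\tau_{N,k}(Y)=\sum_{\Lambda}S_{0\Lambda}^{2-2g}\,\theta_\Lambda^{\,p},\qquad
\theta_\Lambda=e^{\pi\ii(\Lambda,\Lambda+2\rho)/K}.
\end{equation}
Here $\Lambda$ runs over the integrable weights of level $k$, and
$S_{0\Lambda}/S_{00}$ is the quantum dimension of $\Lambda$.

The large $N$ duality of Gopakumar and Vafa \cite{Gop-Vaf} identifies Chern--Simons
theory on $S^3$ with the Gromov--Witten theory of the resolved conifold. It predicted
the Mari\~no--Vafa formula \cite{Mar-Vaf}, which was proved by Liu, Liu and Zhou
\cite{LLZ1, LLZ2} and by Okounkov and Pandharipande \cite{Oko-Pan1}. Since then much
of the duality has been established for links in $S^3$, see for example
\cite{LLLZ, Ekh-She, LPZ}. Much less is known about other three-manifolds. For lens
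spaces and other spherical space forms, a dual is obtained by dividing the conifold
by a finite group \cite{AKMV, Bor-Bri}. It describes the contribution of one flat
connection at a time. That construction is not available when the fundamental group
is infinite, and to our knowledge no Calabi--Yau dual of $Y$ was known for $g\geq 2$.

The resolved conifold is symplectomorphic to the twistor space of $H^4$
\cite{Fin-Pan}, and the boundary of $H^4$ is $S^3$. Our main result is that this
form of the duality extends to $Y$. It holds for the full invariant (\ref{eqn:WRT}).

\begin{Theorem}\label{Duality}
Let $g\geq 2$. Each $Z_{j,d}$ is a rational function of $Q^{1/2}$ with no finite
poles outside $Q=1$, and it vanishes unless $j\geq (g-1)|d|$. Put
\begin{equation}\label{eqn:dictionary}
\lambda=\frac{2\pi}{K},\qquad Q^{1/2}=-e^{\pi\ii N/K}.
\end{equation}
Then for every $m\geq 0$ and $\delta>0$ we have
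\begin{equation}\label{eqn:duality}
\frac{\tau_{N,k}(Y)}{\tau_{N,k}(S^3)^{2-2g}}
=\sum_{j=0}^m\sum_{d}\gamma(d)\,\lambda^{2j}Z_{j,d}(Q)+O(K^{-2m-1})
\end{equation}
as $K\to\infty$, uniformly for $\delta\leq N/K\leq 1-\delta$, where
$$
\gamma(d)=\sum_{a=0}^{N-1}
\exp\left(\frac{\pi\ii\,p}{N}\Big(ka(N-a)-2ad-\frac{d^2}{K}\Big)\right).
$$
\end{Theorem}

The Gauss sum $\gamma(d)$ is a sum over the center of $SU(N)$. For $p=0$ it equals
$N$, and $\tau_{N,k}(\Sigma\times S^1)$ is the Verlinde number $V_g(N,k)$. In this
case (\ref{eqn:duality}) becomes the asymptotic expansion
$$
\log\frac{V_g(N,k)}{N\,S_{00}^{2-2g}}\ \sim\
\sum_{h\geq g}\Big(\frac{2\pi}{K}\Big)^{2h-2}F_h\big(e^{2\pi\ii N/K},1\big).
$$
So the Verlinde numbers count, in the virtual sense, closed minimal surfaces of all
genera in a hyperbolic four-manifold.

The denominator in (\ref{eqn:duality}) corresponds to the maps into fibers, which we
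have left out of $F$. Their moduli space is not compact. We will see that
localization assigns to them $2-2g$ times the potential of the resolved conifold, as
the duality for $S^3$ requires.

The proof of Theorem \ref{Duality} goes through a closed formula for $F$, for which
we need some notation. Put
$$
q=e^{\ii\lambda},\qquad [a]=q^{a/2}-q^{-a/2}.
$$
For a box $x=(i,j)$ of a partition $\mu$, let $c(x)=j-i$ be its content and $\hk(x)$
its hook length. Define
$$
\kappa_\mu=2\sum_{x\in\mu}c(x),\qquad
H_\mu=\prod_{x\in\mu}[\hk(x)],\qquad
B_\mu(q)=\sum_{x\in\mu}q^{c(x)}.
$$
For two partitions $\mu,\nu$, define integers $E^a_{\mu\nu}$ by
$$
E_{\mu\nu}(q)=B_\mu+B_\nu+[1]^2B_\mu B_\nu=\sum_{a\in\bZ}E_{\mu\nu}^a\,q^a,
$$
and let
\begin{eqnarray*}
D_{\mu\nu} & = & \frac{1}{H_\mu H_\nu}\prod_{a\in\bZ}
\big(Q^{1/2}q^{a/2}-Q^{-1/2}q^{-a/2}\big)^{E^a_{\mu\nu}},\\
T_{\mu\nu} & = & (-Q^{1/2})^{|\mu|+|\nu|}\,q^{(\kappa_\mu+\kappa_\nu)/2}.
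\end{eqnarray*}
Finally, let
\begin{equation}\label{eqn:R}
R(\lambda;Q,y)=\sum_{\mu,\nu}D_{\mu\nu}^{2-2g}\,T_{\mu\nu}^{\,p}\,y^{|\mu|-|\nu|}.
\end{equation}
Theorem \ref{Duality} is the combination of the next two theorems.

\begin{Theorem}\label{Gauge}
For $g\geq 2$, all the assertions of Theorem \ref{Duality} hold with $Z_{j,d}$
replaced by the coefficient of $\lambda^{2j}y^d$ in $R$.
\end{Theorem}

\begin{Theorem}\label{String}
For all $g\geq 0$ and $p\geq 0$ with $2g-2+p>0$,
$$
e^{F(\lambda;Q,y)}=R(\lambda;Q,y).
$$
\end{Theorem}

For example, when $g\geq 2$ the first nonzero potential is
$$
F_g=(-1)^{g-1+p}\,(y+y^{-1})\,\frac{Q^{n/2}}{(1-Q)^{2g-2}}.
$$

Theorem \ref{String} also gives a Gromov--Witten description of two-dimensional
Yang--Mills theory with both chiralities. Let $[\mu,\nu]$ be the representation of
$U(N)$ with highest weight $(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1)$. For
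$g\geq 2$, the Gross--Taylor series \cite{Gro-Tay} of a surface of area $A$, in the
sector without abelian flux, is the formal expansion in $1/N$
$$
\sum_{\mu,\nu}(\dim[\mu,\nu])^{2-2g}\,
e^{-\frac{A}{2}\left(|\mu|+|\nu|+\frac{\kappa_\mu+\kappa_\nu}{N}\right)}
y^{|\mu|-|\nu|}
=\exp\sum_h N^{2-2h}F_h^{YM}(A,y).
$$

\begin{Corollary}\label{YM}
Let $g\geq 2$. For $A>0$,
$$
F_h^{YM}(A,y)=\lim_{p\to\infty}\Big(-\frac{A^2}{p^2}\Big)^{h-1}
F_h(Q,y)\Big|_{Q^{1/2}=-e^{-A/2p}}.
$$
For $A=0$ and $p=0$,
$F_h^{YM}(0,y)=\lim_{\epsilon\to 0}(-\epsilon^2)^{h-1}F_h(e^{-\epsilon},y)$.
\end{Corollary}

The closest earlier work is that of Vafa \cite{Vaf} and of Aganagic, Ooguri, Saulina
and Vafa \cite{AOSV}. There the sum (\ref{eqn:R}) appears as the large $N$ limit of
$q$-deformed Yang--Mills theory. It is written as a pairing of two copies of the local
theory of curves of Bryan and Pandharipande \cite{Bry-Pan}, with $|2g-2|$ stacks of
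auxiliary branes inserted. In $X$ the two copies are the two oriented lifts of
$\Sigma$, and the role of the branes is played by the twistor fibers which join them.
Ho\v{r}ava \cite{Hor} proposed that the non-chiral Yang--Mills string localizes on
minimal surfaces. See \cite{CMR} for another approach, and \cite{Dah} and its
references for recent rigorous work on the $1/N$ expansion. The large $N$ limit of
the Verlinde formula is studied by physical methods in \cite{MMPS}.

Twistor spaces have also been proposed before as large $N$ duals. Dijkgraaf, Gukov,
Neitzke and Vafa \cite{DGNV} suggested a duality between topological gauge theory on
a four-manifold and topological strings on its twistor space. Fine \cite{Fin}
suggested that minimal surfaces in $H^4$ bounded by a link are counted by its
HOMFLYPT polynomial. Genus zero invariants of hyperbolic twistor spaces were computed
by Evans \cite{Eva}. It is natural to hope that Theorem \ref{Duality} extends to other
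three-manifolds which bound anti-self-dual Einstein metrics. Our proof uses the circle
action on $Y$, and we claim nothing beyond circle bundles.

Theorem \ref{Gauge} rests on a lower bound for quantum dimensions which is uniform in
the rank and the level. Theorem \ref{String} is proved by localization. The circle
fixes two curves in $X$, and the signed number of invariant spheres joining them is
$2-2g$. The resulting Hodge integrals are evaluated using the Gromov--Witten/Hurwitz
correspondence \cite{Oko-Pan2} and the Calabi--Yau cap of \cite{Bry-Pan}. The cap is
essentially the initial value of the Mari\~no--Vafa series in \cite{LLZ1}.

In Section \ref{dimensions} we identify $D_{\mu\nu}$ with a quantum dimension.
Theorem \ref{Gauge} is proved in Section \ref{gauge}. Theorem \ref{String} and
Corollary \ref{YM} are proved in Section \ref{geometry}.

\section{Quantum Dimensions}\label{dimensions}

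The formulas of this section are known in various forms, see
\cite{Gro-Tay, AOSV}. We prove them in the form we need. Put
$$
\be_\mu(q)=\frac{1}{[1]}+[1]B_\mu(q).
$$
For $|q|>1$ this equals $\sum_{i\geq 1}q^{\mu_i-i+1/2}$. By definition,
\begin{equation}\label{eqn:ee}
E_{\mu\nu}(q)=\be_\mu(q)\be_\nu(q)-\be_\emptyset(q)^2.
\end{equation}
We will also use the following form of the hook-content formula
\cite[I.1, Ex.~1 and I.3, Ex.~1]{Mac}:
\begin{equation}\label{eqn:hook}
\be_\mu(q)\be_\mu(q^{-1})-\be_\emptyset(q)\be_\emptyset(q^{-1})
=-\sum_{x\in\mu}\big(q^{\hk(x)}+q^{-\hk(x)}\big).
\end{equation}
The quantum dimension of a dominant weight $\Lambda=(\Lambda_1,\dots,\Lambda_N)$ is
$$
\dim_q\Lambda=\prod_{i<j}\frac{[\Lambda_i-\Lambda_j+j-i]}{[j-i]}.
$$

\begin{lemma}\label{lem:dim}
Let $s=|\mu|+|\nu|$. The integers $E^a_{\mu\nu}$ are nonnegative and vanish for
$|a|\geq s$. They satisfy
\begin{equation}\label{eqn:moments}
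\sum_aE^a_{\mu\nu}=s,\qquad \sum_a aE^a_{\mu\nu}=\frac{\kappa_\mu+\kappa_\nu}{2}.
\end{equation}
For $N>s$ we have
\begin{equation}\label{eqn:qdim}
\dim_q[\mu,\nu]=\frac{1}{H_\mu H_\nu}\prod_a[N+a]^{E^a_{\mu\nu}}.
\end{equation}
\end{lemma}

\begin{proof}
The vanishing follows from $|c(x)|<|\mu|$ for $x\in\mu$. The identities
(\ref{eqn:moments}) hold because $[1]^2$ has a double zero at $q=1$.

Let $\Lambda=[\mu,\nu]$ and $x_i=\Lambda_i-i+\frac12$. Then
$$
\sum_{i=1}^Nq^{x_i}=\be_\mu(q)+q^{-N}\be_\nu(q^{-1}).
$$
Multiply this by the same identity at $q^{-1}$, and subtract the result for
$\Lambda=0$. By (\ref{eqn:ee}) and (\ref{eqn:hook}), the terms with positive powers
of $q$ give
$$
\sum_{i<j}\big(q^{x_i-x_j}-q^{j-i}\big)
=q^NE_{\mu\nu}(q)-\sum_{x\in\mu}q^{\hk(x)}-\sum_{x\in\nu}q^{\hk(x)}.
$$
Replacing each $\pm q^a$ by a factor $[a]^{\pm1}$, we obtain (\ref{eqn:qdim}).

Letting $q\to 1$, we see that the rational function $\prod_a(N+a)^{E^a_{\mu\nu}}$ of
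$N$ takes integer values at all large integers. It is therefore a polynomial, so
$E^a_{\mu\nu}\geq 0$.
\end{proof}

Define
\begin{equation}\label{eqn:W}
W_\mu=(-1)^{p|\mu|}H_\mu^{2g-2}\,q^{(g-1+p)\kappa_\mu/2}.
\end{equation}
Then (\ref{eqn:moments}) gives
\begin{equation}\label{eqn:summand}
D_{\mu\nu}^{2-2g}\,T_{\mu\nu}^{\,p}
=Q^{n(|\mu|+|\nu|)/2}\,W_\mu W_\nu\prod_a(1-Qq^a)^{(2-2g)E^a_{\mu\nu}}.
\end{equation}
Since $n>0$, this shows that $R$ is a well-defined power series in $Q^{1/2}$.

\section{Proof of Theorem \ref{Gauge}}\label{gauge}

In this section $g\geq 2$. The right-hand side of (\ref{eqn:summand}) is holomorphic
near $\lambda=0$ for $Q\neq 1$, and it vanishes there to order at least
$(2g-2)(|\mu|+|\nu|)$ in $\lambda$. Its Taylor coefficients in $\lambda$ are rational
functions of $Q^{1/2}$ with no finite poles outside $Q=1$. Transposing both partitions
has the same effect as $\lambda\mapsto-\lambda$, so $R$ is even in $\lambda$. This
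proves the assertions on rationality and vanishing. It remains to prove
(\ref{eqn:duality}). We assume (\ref{eqn:dictionary}) and
$\delta\leq N/K\leq 1-\delta$, and we take $K$ large.

A weight $\Lambda$ of level $k$ is determined by its affine Dynkin labels
$$
u_i=\Lambda_i-\Lambda_{i+1}\quad(0<i<N),\qquad u_0=k-\Lambda_1+\Lambda_N.
$$
These are arbitrary nonnegative integers with sum $k$, and we index them by $\bZ/N$.
The quantum dimension is
$$
D(u)=\prod_{1\leq i<j\leq N}
\frac{\sin\big(\pi(j-i+u_i+\dots+u_{j-1})/K\big)}{\sin\big(\pi(j-i)/K\big)}.
$$
This formula makes sense on the whole real simplex $u_i\geq0$, $\sum u_i=k$. Up to a
constant it is the product of the distances between $N$ points on a circle, with
consecutive arcs proportional to $u_i+1$. Hence $D$ is invariant under the cyclic
rotation $\sigma$ of the labels. Let $\|i\|$ be the distance from $i$ to $N\bZ$, and
define the size of $u$ by
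$$
s(u)=\min_{i}\sum_ju_j\,\|j-i\|.
$$

\begin{lemma}\label{lem:concave}
There is a constant $c>0$, depending only on $\delta$, such that
$D(u)\geq e^{c\,s(u)}$.
\end{lemma}

\begin{proof}
Let $v_i$ be the vertex of the simplex with $u_i=k$, and let $\alpha=\pi N/2K$. We
first show that
\begin{equation}\label{eqn:midpoint}
D\Big(\frac{v_0+v_l}{2}\Big)\geq(\sin\alpha)^{-l(N-l)},\qquad 0\leq l<N.
\end{equation}
At this point only the factors with $i\leq l<j$ differ from $1$. Such a factor equals
$$
\frac{\cos\phi}{\sin(\alpha+\phi)},\qquad \phi=\frac{\pi}{K}\Big(j-i-\frac N2\Big).
$$
The involution $(i,j)\mapsto(l+1-i,\,N+l+1-j)$ permutes these $l(N-l)$ pairs and
changes the sign of $\phi$. Since
$$
\frac{\cos^2\phi}{\sin(\alpha+\phi)\sin(\alpha-\phi)}
=\frac{\cos^2\phi}{\cos^2\phi-\cos^2\alpha}\geq\frac{1}{\sin^2\alpha},
$$
we obtain (\ref{eqn:midpoint}).

The function $\log D$ is concave on the simplex, because $\log\sin$ is concave on
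$(0,\pi)$. Every point is the convex combination
$$
u=\sum_{i,j}\frac{u_iu_j}{k^2}\cdot\frac{v_i+v_j}{2}.
$$
By (\ref{eqn:midpoint}), cyclic invariance and $l(N-l)\geq N\|l\|/2$, it follows that
$$
\log D(u)\geq|\log\sin\alpha|\,\frac{N}{2k}\sum_i\frac{u_i}{k}\sum_ju_j\|j-i\|
\geq|\log\sin\alpha|\,\frac{N}{2k}\,s(u).
$$
Finally, $\sin\alpha\leq\cos(\pi\delta/2)$ and $N/k\geq\delta$.
\end{proof}

Suppose that the minimum defining $s(u)$ is attained at $i=0$. Let $\mu$ have $u_j$
columns of length $j$ for $0<j\leq N/2$, and let $\nu$ have $u_j$ columns of length
$N-j$ for $N/2<j<N$. Then $\Lambda=[\mu,\nu]$ as a weight of $SU(N)$, and
$|\mu|+|\nu|=s(u)$. So every weight of size $s$ has the form
\begin{equation}\label{eqn:param}
\sigma^a[\mu,\nu],\qquad 0\leq a<N,\quad|\mu|+|\nu|=s.
\end{equation}
In particular there are at most $Ne^{C\sqrt s}$ of them, for an absolute constant $C$.

Conversely, suppose that $|\mu|+|\nu|=s<\min(N,k)/2$. Then $[\mu,\nu]$ has
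$u_0\geq k-s>s$. Hence it has size $s$, and the minimum is attained only at $i=0$. For
such $s$, therefore, (\ref{eqn:param}) lists each weight of size $s$ exactly once.

\begin{lemma}\label{lem:tail}
For fixed $m$ and $\delta$ we have $\sum_{s(u)>m}D(u)^{2-2g}=O(K^{-2m-1})$.
\end{lemma}

\begin{proof}
Since $D\geq1$, we may assume that $g=2$. By Lemma \ref{lem:concave}, the weights of
size $s>\sqrt K$ contribute at most $N\sum_{s>\sqrt K}e^{C\sqrt s-2cs}$. This decays
faster than any power of $K$.

For $s\leq\sqrt K$ we use (\ref{eqn:qdim}). Its numerator has $s$ factors, each of
modulus at least $2\sin(\pi\delta/2)$. Its denominator has $s$ factors, each of modulus
at most $2\pi s/K$. So $D(u)\geq(c'K/s)^s$ with $c'=c'(\delta)>0$, and the weights of
size $s$ contribute at most $Ne^{C\sqrt s}(s/c'K)^{2s}$. For $m<s\leq 2m+2$ this is
$O(K^{-2m-1})$. For $2m+2<s\leq\sqrt K$ it is at most $N(C'/K)^s$, and the sum of these
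terms is $O(K^{-2m-2})$.
\end{proof}

It remains to compute the twists. With $|\Lambda|=\sum_i\Lambda_i$ we have
$$
(\Lambda,\Lambda+2\rho)=\sum_i\Lambda_i(\Lambda_i+N+1-2i)-\frac{|\Lambda|^2}{N}.
$$
For $\Lambda=[\mu,\nu]$ and $d=|\mu|-|\nu|$, this equals
$N(|\mu|+|\nu|)+\kappa_\mu+\kappa_\nu-d^2/N$. Hence
$$
\theta_{[\mu,\nu]}=T_{\mu\nu}\,e^{-\pi\ii\,d^2/NK}.
$$
If we normalize $\Lambda_N=0$, then $\sigma\Lambda=(k,\Lambda_1,\dots,\Lambda_{N-1})$,
and the same formula gives
$$
\theta_{\sigma\Lambda}=\theta_\Lambda\,e^{\pi\ii(k(N-1)-2|\Lambda|)/N}.
$$
The last factor depends only on $|\Lambda|$ modulo $N$, and $\sigma$ increases
$|\Lambda|$ by $k$. By induction,
$$
\theta_{\sigma^a[\mu,\nu]}=\theta_{[\mu,\nu]}\,e^{\pi\ii(ka(N-a)-2ad)/N}.
$$
Combining this with (\ref{eqn:WRT}), (\ref{eqn:qdim}) and Lemma \ref{lem:tail}, we get
$$
\frac{\tau_{N,k}(Y)}{\tau_{N,k}(S^3)^{2-2g}}
=\sum_{|\mu|+|\nu|\leq m}\gamma(|\mu|-|\nu|)\,D_{\mu\nu}^{2-2g}\,T_{\mu\nu}^{\,p}
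+O(K^{-2m-1}).
$$
Now expand these finitely many terms in $\lambda$ with $Q$ and $\gamma$ held fixed. The
remainders are $O(\lambda^{2m+2})$ uniformly, because $Q$ stays in a compact arc which
avoids $1$, and they are multiplied by $|\gamma|\leq N$. The pairs with
$|\mu|+|\nu|>m$ do not affect $R$ modulo $\lambda^{2m+2}$. This proves
Theorem \ref{Gauge}.

\section{Proof of Theorem \ref{String}}\label{geometry}

\subsection{The Einstein metric}\label{metric}

We use the following result of Przanowski and Tod \cite{Prz, Tod}. Suppose that
$\varphi(x_1,x_2,z)$ satisfies $\varphi_{11}+\varphi_{22}+(e^\varphi)_{zz}=0$, that
$w=1-z\varphi_z/2$ is positive, and that $\vartheta$ is a connection form on a circle
bundle with
$$
d\vartheta=w_1\,dx_2\wedge dz+w_2\,dz\wedge dx_1+(we^\varphi)_z\,dx_1\wedge dx_2.
$$
Then $z^{-2}\big(we^\varphi(dx_1^2+dx_2^2)+w\,dz^2+w^{-1}\vartheta^2\big)$ is Einstein
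with scalar curvature $-12$. Its self-dual Weyl curvature vanishes for the orientation
$dx_1\wedge dx_2\wedge dz\wedge\vartheta$.

Choose a metric $g_\Sigma$ on $\Sigma$ of constant curvature $b\in\{1,0,-1\}$, and put
$$
c=\frac{4\pi p}{\mathrm{Area}(\Sigma)}-b.
$$
Our assumptions on $g$ and $p$ give $c>\max(b,0)$. For $0<z<1$ let
$$
P=(1-z)(c-bz),\qquad U=P-\frac{zP'}{2}=c-\frac{b+c}{2}\,z.
$$
Define $\varphi$ in isothermal coordinates by $e^\varphi(dx_1^2+dx_2^2)=Pg_\Sigma$. It
solves the above equation because $P''=2b$, and
\begin{equation}\label{eqn:w}
w=\frac UP=\frac12\Big(\frac{1}{1-z}+\frac{c}{c-bz}\Big).
\end{equation}
The condition on $\vartheta$ is that $d\vartheta$ be $-(b+c)/2$ times the area form of
$\Sigma$. This form has integral $-2\pi p$, so we may take for $\vartheta$ a connection
form on $Y$, with period $2\pi$ on the fibers. We obtain the metric
\begin{equation}\label{eqn:metric}
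g_M=z^{-2}\big(Ug_\Sigma+w\,dz^2+w^{-1}\vartheta^2\big).
\end{equation}
The substitution $1-z=\varrho^2/2$ shows that it extends smoothly over a copy of
$\Sigma$ at $z=1$. The positive angular form of the normal bundle is $-\vartheta$, so
$\Sigma\cdot\Sigma=-p$. The metric is complete, with conformal boundary $Y$ at $z=0$.
These metrics are not new; compare \cite{Ped, Cal-Sin}.

\begin{lemma}\label{lem:convex}
Let $r$ be the distance from $\Sigma$. Then $r^2$ is strictly convex on
$M\setminus\Sigma$.
\end{lemma}

\begin{proof}
We have $g_M=dr^2+g_r$ with $g_r=z^{-2}Ug_\Sigma+(z^2w)^{-1}\vartheta^2$, and $z$ is a
decreasing function of $r$. The Hessian of $r^2$ is $2\,dr^2+r\,\partial_rg_r$. So it
suffices to show that $z^{-2}U$ has negative derivative in $z$ and that $z^2w$ has
positive derivative. The first derivative is $((b+c)z-4c)/2z^3<0$. The second is
positive by (\ref{eqn:w}), since both $z^2/(1-z)$ and $z^2/(c-bz)$ have positive
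derivative.
\end{proof}

\subsection{Circle action on the twistor space}

The Levi-Civita connection splits $TX$ into a vertical line bundle $V$ and a horizontal
bundle $\pi^*TM$. At a point of $X$, the structure $J$ acts on $\pi^*TM$ as the complex
structure represented by that point. We use the following facts from
\cite[Sections 2--4]{Fin-Pan}, valid for anti-self-dual Einstein metrics of negative
scalar curvature. The form $\omega$ is a multiple of the curvature of $V$, with
$[\omega]=c_1(V)/2$. It is compatible with $J$. There is a natural isomorphism of
complex line bundles
\begin{equation}\label{eqn:V}
V\cong(\det\pi^*TM)^{-1}.
\end{equation}

The circle acts on $M$ by rotating the fibers over $\Sigma$. The induced action on $X$
preserves $\omega$ and $J$. It is Hamiltonian, because it lifts to $V$ and preserves its
connection. Over a point of $\Sigma$ it rotates the twistor sphere with weight one. It
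fixes the two complex structures $\pm I$ which preserve $T\Sigma$, where $I$ induces
the given orientation of $\Sigma$. Thus the fixed locus is
$$
\Sigma_+\sqcup\Sigma_-,
$$
and the action is free elsewhere. Both components are $J$-holomorphic, and
$\pi:\Sigma_\pm\to\Sigma$ is a diffeomorphism of degree $\pm1$.

The normal bundle of $\Sigma_\pm$ is $V\oplus L$, where $L$ is the normal bundle of
$\Sigma$ in $M$ with the complex structure $\pm I$. Passing from $I$ to $-I$ reverses
the orientations of both $\Sigma$ and $L$, so $L$ has degree $-p$ on both curves. By
(\ref{eqn:V}), $V$ has degree $n$ on both curves. In particular
$$
\omega(\Sigma_\pm)=n/2,\qquad d(\Sigma_\pm)=\pm1.
$$
Let $t$ be the equivariant parameter. By (\ref{eqn:V}) we may choose its sign so that
$(V,L)$ has weights $(t,-t)$ along $\Sigma_+$ and $(-t,t)$ along $\Sigma_-$.

\subsection{Moduli space of stable maps}\label{moduli}

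\begin{lemma}\label{lem:compact}
Every component of a map in $\Mbar_h(X,\beta)$ is mapped into $\Sigma_+$, into
$\Sigma_-$, or into a fiber over $\Sigma$. The space $\Mbar_h(X,\beta)$ is compact, and
it is open in the space of all $J$-holomorphic stable maps.
\end{lemma}

\begin{proof}
Let $f$ be the restriction of the map to an irreducible component. By \cite{Eel-Sal},
$\pi\circ f$ is conformal and harmonic. By Lemma \ref{lem:convex} and the maximum
principle, it is either constant or has image in $\Sigma$. Suppose that it is not
constant. Wherever it is an immersion, the complex structure given by $f$ preserves
$T\Sigma$, so $f$ maps into $\Sigma_+$ or $\Sigma_-$. The stable map is connected and
has at least one component of this kind, so the first assertion follows.

Let $\omega_H$ be the horizontal part of $\omega$. The function $\int f^*\omega_H$ is
continuous in the Gromov topology. It vanishes on maps into fibers, and it is at least
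$n/2$ on $\Mbar_h(X,\beta)$. So $\Mbar_h(X,\beta)$ is open and closed. Its members lie
in the compact set $\pi^{-1}(\Sigma)$, and Gromov's compactness theorem applies.
\end{proof}

We use three standard properties of virtual classes.
\begin{enumerate}
\item A compact open set of stable maps carries a virtual class. In virtual dimension
zero, its degree is constant when the set varies in a compact family with the almost
complex structure \cite{Fuk-Ono, Li-Tia1}.
\item For an invariant almost complex structure the virtual localization formula holds.
The weight zero part of the deformation complex defines the virtual class of the fixed
locus, and the remaining part is the virtual normal bundle. See \cite{Gra-Pan}, and
\cite{Che-Li, Hir} for the symplectic case.
\item For a projective target, the symplectic and the algebraic virtual classes agree
\cite{Li-Tia2, Sie}.
\end{enumerate}
The constructions in (1) and (2) take place near the given compact set of maps, so it
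does not matter that $X$ is open. We apply (3) only to the curves $\Sigma_\pm$.

\subsection{Invariant spheres}

Let $J'$ be an invariant compatible almost complex structure, let $\xi$ be the vector
field generating the action, and let $\Phi$ be a moment map. The gradient of $\Phi$ is
$\pm J'\xi$. The orbit of a gradient line from $\Sigma_+$ to $\Sigma_-$ closes up to a
$J'$-holomorphic sphere, which we call a \emph{gradient sphere}. Each component of a
fixed stable map either maps into $\Sigma_\pm$, or covers a gradient sphere and is
totally ramified over its two poles.

For $J$, the gradient spheres are all the fibers over $\Sigma$. We perturb $J$ to make
them isolated. Recall that an invertible real Cauchy--Riemann operator has a sign,
obtained by deforming it to a complex linear operator and transporting the complex
orientation of the determinant line. The same applies to its weight zero part.

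\begin{lemma}\label{lem:spheres}
There are invariant compatible structures $J'$, arbitrarily close to $J$ and equal to
$J$ outside a compact subset of the free locus, with the following properties.
\begin{itemize}
\item[(a)] There are finitely many gradient spheres, each close to a fiber over
$\Sigma$.
\item[(b)] For the degree $l$ cover of a gradient sphere $G$, the weight zero part of
the normal Cauchy--Riemann operator is invertible. Its sign $\epsilon(G)$ does not
depend on $l$.
\item[(c)] $\sum_G\epsilon(G)=2-2g$.
\end{itemize}
\end{lemma}

\begin{proof}
After an affine change we may assume that $\Phi(\Sigma_\pm)=\mp1$. Let
$B=\Phi^{-1}(0)/S^1$, a four-manifold with its symplectic orientation. The gradient
lines which start at a given point of $\Sigma_+$ form a single orbit of the circle, and
so do those which end at a given point of $\Sigma_-$. For $J$ they are the meridians of
a twistor fiber. So for $J'$ near $J$ they reach the level $\Phi=0$, and they define
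embeddings
$$
\iota_\pm:\Sigma_\pm\to B.
$$
Gradient spheres correspond to intersection points of $\iota_+$ and $\iota_-$.

We first compute the intersection number, using $J$. The gradient flow identifies a
neighborhood of $\iota_+(\Sigma_+)$ with the corresponding neighborhood in the reduced
space at a level just above $-1$, preserving orientations. Since $V$ and $L$ have
opposite weights, the latter is a neighborhood of the zero section in $V\otimes L$.
Hence
$$
\iota_+\cdot\iota_+=\deg(V\otimes L)=2g-2.
$$
For $J$, the two embeddings have the same image, and $\iota_-^{-1}\circ\iota_+$ covers
the identity of $\Sigma$. It therefore reverses the complex orientations, and
\begin{equation}\label{eqn:intersection}
\iota_+\cdot\iota_-=2-2g.
\end{equation}

Next we perturb. Consider a small invariant change of the vector field $J\xi$, with
compact support in $\{-\frac12<\Phi<0\}$. The new vector field and $\xi$ span a
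symplectic plane. Define $J'$ on this plane by sending $\xi$ to the new vector field,
and on its symplectic complement by polar decomposition. In this way we can move
$\iota_+$ by any small isotopy while keeping $\iota_-$ fixed. We make the two embeddings
transverse, which gives (a).

Let $G$ be a gradient sphere. An invariant section of its normal bundle is determined
by its values along one gradient line. On such sections the Cauchy--Riemann equation is
the linearized gradient equation modulo $TG$. Evaluation at the level $\Phi=0$
identifies the solutions of this ordinary differential equation with $TB$. The solutions
which extend over the pole on $\Sigma_\pm$ are those which stay bounded there. They form
the tangent plane of $\iota_\pm$, which evaluation at the pole identifies with
$T\Sigma_\pm$. So the weight zero operator has the kernel, cokernel and determinant line
of
$$
T\Sigma_+\oplus T\Sigma_-\to TB.
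$$
By transversality it is invertible. This description persists when the operator is
deformed invariantly to a complex linear one, and at the end of the deformation the
displayed map is complex linear. Hence $\epsilon(G)$ is the local intersection number of
$\iota_+$ and $\iota_-$, and (c) follows from (\ref{eqn:intersection}).

For the degree $l$ cover, the weight zero sections are pulled back from $G$. They satisfy
the same differential equation and the same boundedness conditions, with the time
variable rescaled by $l$. This proves (b).
\end{proof}

Fix $h$ and $\beta$, and take $J'$ sufficiently close to $J$. Consider the
$J'$-holomorphic stable maps of this genus and class which lie over $\{r\leq1\}$ and
satisfy $\int f^*\omega_H\geq n/4$. By Lemma \ref{lem:compact} and Gromov compactness,
they satisfy both inequalities strictly. The same is true along a short path from $J$ to
$J'$. So they form a compact open set with the same virtual degree as
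$\Mbar_h(X,\beta)$. By Lemma \ref{lem:spheres}(a), its fixed points are the fixed stable
maps which have positive degree over $\Sigma_+$ or over $\Sigma_-$.

\subsection{Virtual localization}

Let $C$ be a smooth projective curve of genus $g$. Let $L_1$ and $L_2$ be line bundles on
$C$ of degrees $(k_1,k_2)$ and weights $(t,-t)$. Put
$$
v=\ii\,t\lambda,
$$
and define the generating series of Hodge integrals
$$
\langle z_1,\dots,z_m\rangle^t_d=\sum_h\lambda^{2h-2}
\int_{[\Mbar^\bullet_{h,m}(C,d)]^{\vir}}
e\big(-R^\bullet\varpi_*f^*(L_1\oplus L_2)\big)
\prod_{j=1}^m\frac{\mathrm{ev}_j^*[\mathrm{pt}]}{z_j^{-1}-\psi_j}.
$$
Here $\varpi$ is the universal curve and $f$ is the universal map. The domain may be
disconnected, with $1-h=\chi(\cO)$. Each connected component must have positive degree
or carry a marked point. We also allow an unstable component of genus zero and degree
zero with one marked point $j$, and let it contribute the factor $v^{-2}z_j^{-1}$.
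Unless otherwise stated, $(k_1,k_2)=(n,-p)$.

The fixed loci are indexed by bipartite graphs. A vertex is a connected stable map to
$\Sigma_+$ or $\Sigma_-$, or an unstable point. An edge is a cover of a gradient sphere.
Let $F^{\mathrm{fib}}$ be the sum of the localization contributions of the connected
graphs which have an edge and whose vertices all have degree zero. By the previous
subsection, the connected graphs with a vertex of positive degree sum to $F$.

\begin{proposition}\label{prop:local}
With $Q_\pm=Q^{n/2}y^{\pm1}$, we have
\begin{eqnarray*}
e^{F+F^{\mathrm{fib}}} & = & \sum_{d_+,d_-\geq0}Q_+^{d_+}Q_-^{d_-}
\sum_{m\geq0}\frac1{m!}\sum_{l_1,\dots,l_m\geq1}\
\prod_{j=1}^m\frac{(2-2g)\,v^2Q^{l_j}}{l_j}\\
&& \qquad\cdot
\Big\langle\frac{l_1}{t},\dots,\frac{l_m}{t}\Big\rangle^t_{d_+}
\Big\langle-\frac{l_1}{t},\dots,-\frac{l_m}{t}\Big\rangle^{-t}_{d_-}.
\end{eqnarray*}
\end{proposition}

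\begin{proof}
Normalize the domain of a fixed map at the nodes where edges are attached. The
deformation complex is the sum of the complexes of the vertices and the edges and of the
lines which smooth these nodes, minus one copy of $T_xX$ for each node, where $x$ is the
image of the node.

Consider first the weight zero part. A vertex contributes the deformation complex of a
stable map to $\Sigma_\pm$. For an edge over $G$, the tangential weight zero deformation
cancels against the automorphism of the domain. By Lemma \ref{lem:spheres}(b) the rest is
acyclic, and it contributes the sign $\epsilon(G)$. The summand $T_x\Sigma_\pm$ of
$T_xX$ imposes the condition that the marked point be mapped to the pole of $G$. Hence the
virtual class of the fixed locus is the product of the virtual classes of the vertices,
capped with $\mathrm{ev}^*[\mathrm{pt}]$ at each marked point, and multiplied by the signs
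of the edges. In particular, a vertex of degree zero with two or more edges contributes
zero, whether or not it is stable.

The virtual normal bundle is an equivariant index, so we may compute it with complex
linear operators. A vertex contributes $e(-R^\bullet\varpi_*f^*(V\oplus L))$. A node on
$\Sigma_\pm$ at the end of an edge of degree $l$ contributes
$$
\frac{-t^2}{\pm t/l-\psi}.
$$
A free end of an edge contributes $\pm t/l$, from the automorphisms of the domain. This
agrees with our convention for unstable components, once the factor $-t^2$ is included.

The normal bundle of $G$ has weights $(0,-t)$ at $\Sigma_+$ and $(t,0)$ at $\Sigma_-$.
These weights determine the index, which is therefore that of $\cO(-1)\oplus\cO(-1)$. On
the degree $l$ cover, $H^1$ has the weights $\pm it/l$ for $1\leq i<l$. The nonzero weights
of $H^0$ of the pullback of $TG$ are $\pm it/l$ for $1\leq i\leq l$. The ratio of the
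products is $-1/t^2$, and the deck transformations give a further factor $1/l$.

For a graph with $m$ edges and vertex genera $h_a$, the genus of the domain is given by
$2h-2=\sum_a(2h_a-2)+2m$. Thus each edge, together with the numerators at its two ends,
carries the factor
$$
\epsilon(G)\,Q^l\cdot\frac{-1}{lt^2}\cdot(-t^2)^2\cdot\lambda^2
=\epsilon(G)\,\frac{v^2Q^l}{l}.
$$
The vertex integrals do not depend on $G$, so we may sum over $G$ using
Lemma \ref{lem:spheres}(c). The exponential of the sum over connected graphs is the sum
over all graphs. Labelling the edges and dividing by $m!$ gives the stated formula.
\end{proof}

\subsection{The Hodge integrals}

For a partition $\mu$, let $\be_\mu(e^z)$ denote the Laurent series in $z$ obtained by
setting $q^{1/2}=e^{z/2}$. The case $m=0$ of the next proposition is contained in
\cite[Theorem 7.1]{Bry-Pan}, and we follow the method of that paper.

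\begin{proposition}\label{prop:vertex}
With $W_\mu$ as in (\ref{eqn:W}),
$$
\langle z_1,\dots,z_m\rangle^t_d
=\sum_{|\mu|=d}W_\mu\prod_{j=1}^m\frac{\be_\mu(e^{vz_j})}{v}.
$$
\end{proposition}

\begin{proof}
We consider the same series for arbitrary degrees $(k_1,k_2)$, and for maps relative to
points of $C$ with ramification profiles $\eta^1,\eta^2,\dots$. Let $\chi_\mu$ be the
irreducible characters of $S_d$, of dimension $\dim\mu$. Let $l(\eta)$ be the length of
$\eta$, and let $z_\eta$ be the order of the centralizer of a permutation of cycle type
$\eta$. Put
$$
\Delta_\mu=\frac{v^d\,d!}{\dim\mu},\qquad
f_\eta(\mu)=v^{-l(\eta)}\Delta_\mu\frac{\chi_\mu(\eta)}{z_\eta}.
$$
We use three known results.

(i) By the degeneration formula \cite{Li}, \cite[Theorem 3.2]{Bry-Pan}, the series of a
glued curve is obtained by summing over the profile $\eta$ at the node with the weight
$z_\eta(-t^2\lambda^2)^{l(\eta)}=z_\eta v^{2l(\eta)}$. The degrees $(k_1,k_2)$ add, and the
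point conditions may be placed on either piece. By the orthogonality of characters,
\begin{equation}\label{eqn:orth}
\sum_\eta z_\eta v^{2l(\eta)}f_\eta(\mu)f_\eta(\nu)=\Delta_\mu^2\,\delta_{\mu\nu}.
\end{equation}

(ii) If $L_1$ and $L_2$ are trivial, Mumford's relation reduces the Euler class to the
constant $(-t^2)^{h-1}$. The Gromov--Witten/Hurwitz correspondence
\cite[Theorem 1]{Oko-Pan2} then evaluates the series as
\begin{equation}\label{eqn:GWH}
\sum_{|\mu|=d}\Delta_\mu^{2g-2}\prod_if_{\eta^i}(\mu)
\prod_j\frac{\be_\mu(e^{vz_j})}{v}.
\end{equation}
For $v=1$ this is the formula of \cite{Oko-Pan2}, with the same convention for unstable
components. The powers of $v$ come from the dimension constraint for
$\prod_j\psi_j^{a_j}$, which is
$2h-2=d(2g-2)+\sum_i(d-l(\eta^i))+\sum_ja_j$.

(iii) Take $C=\bP^1$ with degrees $(-1,0)$, one relative point and no marked points. By
\cite[Section 6]{Bry-Pan}, the series is
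$$
\frac{(-1)^d}{(t\lambda)^{l(\eta)}z_\eta}\prod_i\frac{1}{2\sin(\eta_i\lambda/2)}
=\frac{(-1)^d}{v^{l(\eta)}z_\eta}\prod_i\frac{-1}{[\eta_i]}.
$$
For degrees $(0,-1)$ one replaces $t$ by $-t$, which multiplies the series by
$(-1)^{l(\eta)}$.

The $f_\eta(\mu)$ form an invertible matrix. So we may write the series of a genus $g$
curve with one relative point and no marked points as
$\sum_\mu a_\mu(g|k_1,k_2)f_\eta(\mu)$. By (ii), $a_\mu(g|0,0)=\Delta_\mu^{2g-2}$.

The product $\prod_i(-1/[\eta_i])$ is the power sum $p_\eta$ evaluated at
$(q^{1/2},q^{3/2},\dots)$. As in \cite[Section 2]{LLZ1}, we expand it in Schur functions,
using
$$
p_\eta=\sum_\mu\chi_\mu(\eta)s_\mu,\qquad
s_\mu(q^{1/2},q^{3/2},\dots)=(-1)^d\,\frac{q^{-\kappa_\mu/4}}{H_\mu}.
$$
The transpose $\mu'$ satisfies $\chi_{\mu'}(\eta)=(-1)^{d-l(\eta)}\chi_\mu(\eta)$ and
$\kappa_{\mu'}=-\kappa_\mu$. Hence (iii) gives
$$
a_\mu(0|-1,0)=\frac{q^{-\kappa_\mu/4}}{\Delta_\mu H_\mu},\qquad
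a_\mu(0|0,-1)=\frac{(-1)^dq^{\kappa_\mu/4}}{\Delta_\mu H_\mu}.
$$

Now join $C$ to one of these two caps through a sphere with three relative points and
trivial bundles. By (\ref{eqn:orth}) and (\ref{eqn:GWH}), lowering $k_1$ by one multiplies
$a_\mu$ by $\Delta_\mu^2a_\mu(0|-1,0)$, and lowering $k_2$ by one multiplies it by
$\Delta_\mu^2a_\mu(0|0,-1)$. These factors are invertible, so for all integers $k_1,k_2$,
$$
a_\mu(g|k_1,k_2)=(-1)^{dk_2}\,\Delta_\mu^{2g-2-k_1-k_2}\,H_\mu^{k_1+k_2}\,
q^{(k_1-k_2)\kappa_\mu/4}.
$$
For $(k_1,k_2)=(n,-p)$ this is $W_\mu$. Finally, we close the relative point with a sphere
which has trivial bundles and carries all the point conditions. The proposition then
follows from (\ref{eqn:orth}) and (\ref{eqn:GWH}).
\end{proof}

\subsection{Final calculations}

We substitute Proposition \ref{prop:vertex} into Proposition \ref{prop:local}. On
$\Sigma_+$ an edge of degree $l$ has $z=l/t$, so $e^{vz}=q^l$. On $\Sigma_-$ both $v$ and
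$z$ change sign, so the argument is again $q^l$. For given partitions $\mu$ and $\nu$, the
edge therefore contributes
$$
\frac{(2-2g)v^2Q^l}{l}\cdot\frac{\be_\mu(q^l)}{v}\cdot\frac{\be_\nu(q^l)}{-v}
=-(2-2g)\frac{Q^l}{l}\,\be_\mu(q^l)\be_\nu(q^l).
$$
The sum over $m$ is an exponential series, and we obtain
$$
e^{F+F^{\mathrm{fib}}}=\sum_{\mu,\nu}W_\mu W_\nu\,Q_+^{|\mu|}Q_-^{|\nu|}
\exp\Big(-(2-2g)\sum_{l\geq1}\frac{Q^l}{l}\,\be_\mu(q^l)\be_\nu(q^l)\Big).
$$
The graphs whose vertices all have degree zero give the term $\mu=\nu=\emptyset$. Thus
$$
F^{\mathrm{fib}}=(2-2g)\sum_{l\geq1}\frac{Q^l}{l\,(2\sin(l\lambda/2))^2},
$$
which is $2-2g$ times the potential of the resolved conifold. Dividing by
$e^{F^{\mathrm{fib}}}$ and using (\ref{eqn:ee}), we find
\begin{eqnarray*}
e^F & = & \sum_{\mu,\nu}W_\mu W_\nu\,Q_+^{|\mu|}Q_-^{|\nu|}
\exp\Big(-(2-2g)\sum_{l\geq1}\frac{Q^l}{l}E_{\mu\nu}(q^l)\Big)\\
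& = & \sum_{\mu,\nu}Q^{n(|\mu|+|\nu|)/2}\,y^{|\mu|-|\nu|}\,W_\mu W_\nu
\prod_a(1-Qq^a)^{(2-2g)E^a_{\mu\nu}}.
\end{eqnarray*}
By (\ref{eqn:summand}) this is $R$. This proves Theorem \ref{String}, and with it
Theorem \ref{Duality}.

To deduce Corollary \ref{YM}, put
$$
\lambda=\frac{\ii\,\epsilon}{N},\qquad Q^{1/2}=-e^{-\epsilon/2},
$$
so that $\lambda^{2h-2}=(-\epsilon^2)^{h-1}N^{2-2h}$. Then
$$
T_{\mu\nu}^{\,p}
=e^{-\frac{p\epsilon}{2}\left(|\mu|+|\nu|+\frac{\kappa_\mu+\kappa_\nu}{N}\right)},\qquad
D_{\mu\nu}^{-1}=\pm\frac{\prod_{x\in\mu\sqcup\nu}\sinh\big(\epsilon\,\hk(x)/2N\big)}
{\prod_a\sinh\big(\epsilon(N+a)/2N\big)^{E^a_{\mu\nu}}}.
$$
As $\epsilon\to0$, the last expression converges to $\pm1/\dim[\mu,\nu]$ by
Lemma \ref{lem:dim}. The convergence is uniform for $1/N$ in a small disc, so it holds for
each Taylor coefficient in $1/N$. Only finitely many pairs $(\mu,\nu)$ contribute to a given
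power of $1/N$. Taking $\epsilon=A/p$ with $p\to\infty$ gives the first formula of the
corollary, and taking $p=0$ gives the second.

\end{document}
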